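\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\alph{enumi}}

\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
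\newcommand{\nvol}{\widehat{\operatorname{vol}}}
\DeclareMathOperator{\Fvol}{Fvol}
\DeclareMathOperator{\fpt}{fpt}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\adj}{adj}

\begin{document}

\title[$F$-signature and normalized volume]{$F$-signature of pairs and the normalized volume of klt singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{13A35, 13H15, 14B05}
\keywords{$F$-signature, $F$-volume, normalized volume, $F$-pure threshold, reduction modulo $p$}

\begin{abstract}
We show that for $p \gg 0$ the $F$-signature of the reduction modulo $p$ of a klt triple $(R,\Delta,\fa^t)$ agrees with its normalized volume up to explicit factors that depend only on the dimension. This follows from the convergence of the $F$-volume to the normalized volume, which answers a question of C.~Li, Y.~Liu and C.~Xu. As applications, we prove that the limit $F$-signature of every klt surface pair exists and equals one quarter of the normalized volume, and we compare $F$-pure and log canonical thresholds uniformly over all ideals.
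\end{abstract}

\maketitle

\section{Introduction}

The $F$-signature of a local ring of characteristic $p>0$ is the asymptotic proportion of free summands in its Frobenius pushforwards. M.~Blickle, K.~Schwede and K.~Tucker extended this invariant to pairs, in particular to triples $(R,\Delta,\fa^t)$. Generalizing \cite{Tuc12,AL03}, they proved that it exists and that it is positive exactly for strongly $F$-regular pairs \cite[Theorems 3.11 and 3.18]{BST12}. A complex klt singularity has strongly $F$-regular reductions for $p \gg 0$, so their theorem attaches to it one positive number for each large prime. This article is about the size of these numbers.

\begin{question}[{\textit{cf.} \cite[Question 5.9]{CRST18}, \cite[Conjecture 6.15]{Zhu23}}]
\label{ques:main}
Which invariant of a complex klt singularity governs the $F$-signatures of its reductions modulo $p \gg 0$?
\end{question}

In this introduction we take all data to be defined over $\Z$, so that the reductions are indexed by primes, and we write $d$ for the dimension. That the $F$-signatures stay away from zero was shown only very recently, by R.~Ajit and D.~Apsley \cite{AA26} and independently by H.~Luo and T.~Polstra \cite{LuP26}, after partial results in \cite{TY25,LiP26}. Their lower bounds are expressed through the $F$-pure threshold of a Jacobian element of a Noether normalization.

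The expected answer to Question~\ref{ques:main} is the normalized volume $\nvol$ of C.~Li \cite{Li18}. It is conjectured that $\liminf_p s(R_p) \geq \nvol(R)/d^d$, or at least that this holds with some positive dimensional constant in place of $1/d^d$; see \cite[Conjecture 6.15]{Zhu23} and the discussion following it. The closest known results are the following. When $R$ is standard graded, Luo and Polstra obtain a lower bound $C\cdot\nvol^{\,d}$, where $C$ depends on the dimension and the embedding dimension \cite[Main Theorem 3]{LuP26}. Y.~Liu and S.~Pande compare the two invariants for a class of threefold singularities \cite{LiP26}. We prove the conjecture with a dimensional constant, for all klt triples.

\medskip
\noindent
{\bfseries Corollary~\ref{cor:signature}.}
\textit{If $(R,\Delta,\fa^t)$ is a complex klt triple of dimension $d$, then}
\[
\frac{\nvol(R,\Delta,\fa^t)}{d^d\, d!}
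\;\leq\; \liminf_{p\to\infty} s(R_p,\Delta_p,\fa_p^t)
\;\leq\; \limsup_{p\to\infty} s(R_p,\Delta_p,\fa_p^t)
\;\leq\; \frac{\nvol(R,\Delta,\fa^t)}{d!}.
\]
\medskip

The new part is the first inequality. It comes from an exact limit formula. By \cite{Liu18}, the normalized volume is the infimum of $\lct(\fb)^d\mult(\fb)$ over all ideals $\fb$ primary to the maximal ideal $\m$. The \emph{$F$-volume} $\Fvol$ is the same infimum in characteristic $p$, with $F$-pure thresholds in place of log canonical thresholds. Liu showed that it lies between $d!\,s$ and $d^d d!\,s$, where $s$ is the $F$-signature \cite[Section 6.3]{LLX20}. Our main theorem answers the question raised there and again in \cite[Problem 46]{XZ26}.

\begin{theorem*}[Theorem~\ref{thm:limit}]
If $(R,\Delta)$ is a complex klt pair, then
\[
\lim_{p\to\infty}\Fvol(R_p,\Delta_p)=\nvol(R,\Delta).
\]
\end{theorem*}

Here is the idea of the proof. For one fixed ideal, the $F$-pure thresholds of the reductions converge to the log canonical threshold \cite{HY03,Tak04}, and the convergence is uniform on bounded families of ideals. The ideals that nearly compute $\Fvol(R_p,\Delta_p)$, however, might become more complicated as $p$ grows. We show that one can replace them by ideals containing $\m^m$, at the cost of an error which tends to zero with $1/m$ independently of $p$ (Theorem~\ref{thm:approx}). There are two steps. First, every finite-dimensional algebra carries a canonical filtration minimizing a convex energy. Applied to the quotient by a splitting ideal, this produces nearly optimal ideals that are invariant under a large group of automorphisms. Second, an invariant ideal is a Frobenius power up to a controlled factor, and its Frobenius root is the bounded ideal we need.

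The automorphisms come from Taylor expansions with Jacobian denominators. These expansions, and the invariance of splitting ideals under their coefficients, are the tools of \cite{AA26,LuP26}, and Section~\ref{sec:stable} is a variant of their constructions. The two steps just described are what we add.

Section~\ref{sec:applications} contains two further applications.

\begin{theorem*}
Let $(R,\Delta)$ be a complex klt pair of dimension $d$.
\begin{itemize}
\item[(i)] \textnormal{(Theorem~\ref{thm:surfaces})} If $d=2$, then $\lim_{p\to\infty}s(R_p,\Delta_p)$ exists and equals $\nvol(R,\Delta)/4$.
\item[(ii)] \textnormal{(Theorem~\ref{thm:thresholds})} Fix $\eps>0$. For $p\gg0$, every non-zero proper ideal $\ff\subseteq R_p$ satisfies
\[
\left(\tfrac1d-\eps\right)\lct(\ff)\leq\fpt(\ff)\leq\lct(\ff),
\]
where the thresholds are taken with respect to $(R_p,\Delta_p)$.
\end{itemize}
\end{theorem*}

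The formula in (i) was found for binomial curves in the plane, and predicted for homogeneous plane curves, in \cite[Section 7]{BCPT26}. The examples of Section~\ref{sec:examples} show that the constant $1/d$ in (ii) and the upper bound in Corollary~\ref{cor:signature} are optimal. For $d\geq3$ we prove neither the conjectured constant $1/d^d$, which we miss by the factor $d!$, nor the existence of $\lim_p s(R_p,\Delta_p)$.

\section{Preliminaries}
\label{sec:prelim}

Throughout, $(R,\m)$ is the local ring at a closed point of a normal variety of dimension $d\geq1$ over an algebraically closed field $k$, and $K$ is its fraction field. We write $\ell$ for length and $\mult(\fb)$ for the Hilbert--Samuel multiplicity of an $\m$-primary ideal $\fb$. For $0\neq c\in\m$, we write $\mult(R/c)$ for the multiplicity of the local ring $R/cR$.

A \emph{triple} $(R,\Delta,\fa^t)$ consists of an effective $\Q$-divisor $\Delta$ such that $K_R+\Delta$ is $\Q$-Cartier, a non-zero ideal $\fa$, and $t\in\R_{\geq0}$. A \emph{pair} $(R,\Delta)$ is a triple with $t=0$. If $E$ is a prime divisor on a normal birational model of $\Spec R$, let $A_\Delta(E)$ be its log discrepancy for $(R,\Delta)$, and put $A(E)=A_\Delta(E)-t\ord_E(\fa)$. The triple is \emph{klt} if $A(E)>0$ for all $E$. In any characteristic, the log canonical threshold of a non-zero proper ideal $\ff$ with respect to the triple is
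\[
\lct(\ff)=\inf\{\,A(E)/\ord_E(\ff)\mid \ord_E(\ff)>0\,\}.
\]
The \emph{normalized volume} of a klt triple over $\C$ is
\[
\nvol(R,\Delta,\fa^t)=\inf\{\,\lct(\fb)^d\mult(\fb)\mid \fb \text{ is $\m$-primary}\,\}.
\]
For pairs this agrees with the valuative definition by \cite[Theorem 27]{Liu18}, and it is positive by \cite{Li18}. It is then positive for klt triples too, since $A$ is at least a positive multiple of $A_\Delta$.

From here until the end of Section~\ref{sec:fvolume}, the field $k$ has characteristic $p>0$.

\subsection{$p$-families of ideals}

Fix $e_0\in\Z_{>0}$. The letters $q$ and $q'$ will denote numbers $p^e$ with $e$ a positive multiple of $e_0$. The following terminology is adapted from \cite{HJ18}.

\begin{definition}
A \emph{$p$-family} $L_\bullet$ is a sequence of proper ideals $L_q\subseteq R$ such that $\m^{[q]}\subseteq L_q$ and $L_q^{[q']}\subseteq L_{qq'}$ for all $q,q'$. For a non-zero proper ideal $\ff$, let $\nu_\ff(q)$ be the least $n$ with $\ff^n\subseteq L_q$. We set
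\[
\theta(\ff)=\lim_{q\to\infty}\frac{\nu_\ff(q)}{q},\qquad
s(L_\bullet)=\liminf_{q\to\infty}\frac{\ell(R/L_q)}{q^d},\qquad
\Fvol(L_\bullet)=\inf_{\fb\ \m\text{-primary}}\theta(\fb)^d\mult(\fb).
\]
\end{definition}

If $\ff$ is generated by $g$ elements, the pigeonhole principle gives
\begin{equation}
\label{eq:pigeon}
\ff^{\,j}\subseteq(\ff^n)^{[q']}\qquad\text{whenever } j>q'(n-1)+g(q'-1).
\end{equation}

\begin{lemma}
\label{lem:theta}
Let $L_\bullet$ be a $p$-family and $\ff$ a non-zero proper ideal.
\begin{enumerate}
\item The limit $\theta(\ff)$ exists, and $\theta(\ff')\leq\theta(\ff)$ for $0\neq\ff'\subseteq\ff$.
\item We have $\theta(\ff^n)=\theta(\ff)/n$ and $\theta(\ff^{[q]})=\theta(\ff)/q$.
\item If $\ff^n\subseteq L_q$, then $\theta(\ff)\leq(n+d-1)/q$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\ff$ has $g$ generators, then \eqref{eq:pigeon} gives $\nu_\ff(qq')\leq q'(\nu_\ff(q)+g-1)$. So the upper limit of the sequence is at most $(\nu_\ff(q)+g-1)/q$ for every $q$, and the limit exists. Monotonicity and the formula for $\ff^n$ are clear. If $\fq$ is a reduction of $\ff$, then $\ff^{n+r}\subseteq\fq^n\subseteq\ff^n$ for some $r$ and all $n$, so $\theta(\fq)=\theta(\ff)$. This finishes (b), because $\ff^{[q]}$ is a reduction of $\ff^q$. As $k$ is infinite, $\ff$ has a reduction with at most $d$ generators, and the first estimate applied to this reduction proves (c).
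\end{proof}

The next lemma is a case of the uniform Hilbert--Kunz estimates of \cite{Tuc12}.

\begin{lemma}
\label{lem:lech}
There is a constant $C_R$ such that $\mult(J)\leq d!\,\ell(R/J)+C_R\,q^{d-1}$ for all $q$ and all proper ideals $J\supseteq\m^{[q]}$.
\end{lemma}

\begin{proof}
Choose an exact sequence $R^{\oplus p^d}\to F_*R\to M\to0$ with $\dim M<d$, and a constant $C$ with $\ell(M/\m^{[p^i]}M)\leq Cp^{i(d-1)}$ for all $i$. Tensoring with $R/J^{[p^i]}$ gives
\[
\ell(R/J^{[p^{i+1}]})\leq p^d\,\ell(R/J^{[p^i]})+C(qp^i)^{d-1}.
\]
Since $\sum_{i\geq0}p^{-i-d}\leq1$, it follows that $p^{-id}\ell(R/J^{[p^i]})\leq\ell(R/J)+Cq^{d-1}$ for all $i$. Now use $J^{[p^i]}\subseteq J^{p^i}$ and let $i\to\infty$.
\end{proof}

\begin{proposition}[{Y.~Liu, \textit{cf.} \cite[Section 6.3]{LLX20}}]
\label{prop:liu}
Every $p$-family satisfies
\[
d!\,s(L_\bullet)\leq\Fvol(L_\bullet)\leq d^d\,d!\,s(L_\bullet).
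\]
\end{proposition}

\begin{proof}
For $\m$-primary $\fb$ we have $\ell(R/L_q)\leq\ell(R/\fb^{\nu_\fb(q)})$, which gives the first inequality. Lemmas~\ref{lem:theta}(c) and~\ref{lem:lech} give $\theta(L_q)^d\mult(L_q)\leq d^d\bigl(d!\,\ell(R/L_q)/q^d+C_R/q\bigr)$, and the second follows.
\end{proof}

\subsection{The $p$-family of a triple}
\label{sec:triple}

Let $(R,\Delta,\fa^t)$ be a sharply $F$-pure triple such that the Cartier index of $K_R+\Delta$ is prime to $p$. Choose $e_0$ so that $(p^{e_0}-1)(K_R+\Delta)$ is Cartier and the Cartier algebra of the triple contains a surjective map in degree $e_0$. For $q=p^e$, the $F^e_*R$-module $\Hom_R(F^e_*R((q-1)\Delta),R)$ then has a single generator $\Phi_q$. We view $\Phi_q$ as an additive map $R\to R$, and we may take $\Phi_{qq'}=\Phi_q\circ\Phi_{q'}$ \cite[Section 3]{Sch09}. By \cite[Proposition 3.5 and Theorem 3.11]{BST12},
\[
s(R,\Delta,\fa^t)=\lim_{q\to\infty}\frac{\ell(R/I_q)}{q^d},\qquad\text{where }
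I_q=\{\,r\in R\mid\Phi_q(r\,\fa^{\lceil t(q-1)\rceil})\subseteq\m\,\}\neq R.
\]
To obtain a $p$-family we lower the exponent of $\fa$ slightly. Fix an integer $\gamma$ such that $\fa$ is generated by $\gamma$ elements, and define
\begin{equation}
\label{eq:Lq}
L_q=\{\,r\in R\mid\Phi_q(r\,\fa^{n_q})\subseteq\m\,\},\qquad n_q=\max\{0,\lfloor t(q-1)\rfloor-\gamma\}.
\end{equation}

\begin{lemma}
\label{lem:triple}
In this setting, let $\ff$ be a non-zero proper ideal.
\begin{enumerate}
\item $L_\bullet$ is a $p$-family, and $s(L_\bullet)=s(R,\Delta,\fa^t)$.
\item $A(E)\geq\theta(\ff)\ord_E(\ff)$ for every $E$. In particular $A(E)\geq 0$ and $\theta(\ff)\leq\lct(\ff)$.
\item If $(R,\Delta,\fa^t\ff^u)$ is sharply $F$-pure, then $u\leq\theta(\ff)$.
\item If $t=0$, then $\theta(\ff)=\fpt(\ff)$, so that $\Fvol(L_\bullet)=\Fvol(R,\Delta)$. Moreover
\[
2^{d-1}d!\,s(R,\Delta)\leq\Fvol(R,\Delta).
\]
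\end{enumerate}
\end{lemma}

\begin{proof}
(a) Clearly $\m^{[q]}\subseteq L_q\subseteq I_q\neq R$. If $n_q>0$, then $n_{qq'}\geq q'(n_q+\gamma)-\gamma$, so $\fa^{n_{qq'}}\subseteq(\fa^{n_q})^{[q']}$ by \eqref{eq:pigeon}. This inclusion is trivial if $n_q=0$. For $r\in L_q$ we get
\[
\Phi_{qq'}(r^{q'}\fa^{n_{qq'}})\subseteq\Phi_q\bigl(\Phi_{q'}((r\,\fa^{n_q})^{[q']})\bigr)\subseteq\Phi_q(r\,\fa^{n_q})\subseteq\m,
\]
so $L_\bullet$ is a $p$-family. If $0\neq g\in\fa^{\gamma+1}$, then $I_q\subseteq(L_q:g)$. As in \cite[Lemma 4.17]{BST12}, this gives $\ell(I_q/L_q)\leq\ell(R/(L_q+gR))=O(q^{d-1})$.

(b) Let $\nu=\nu_\ff(q)$. There is $z\in\fa^{n_q}\ff^{\nu-1}$ with $\Phi_q(z)=1$. The pair $(R,\Delta+\frac1{q-1}\Div z)$ is then sharply $F$-pure, hence log canonical by \cite[Theorem 3.3]{HW02}. Thus
\[
(q-1)A_\Delta(E)\geq n_q\ord_E(\fa)+(\nu-1)\ord_E(\ff).
\]
Divide by $q$ and let $q\to\infty$.

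(c) By composing a splitting with itself, we find infinitely many $q$ with $\ff^{\lceil u(q-1)\rceil}\not\subseteq I_q$. Since $L_q\subseteq I_q$, the claim follows.

(d) Here $L_q=I_q$. If $u<\theta(\ff)$, then $\ff^{\lceil u(q-1)\rceil}\not\subseteq I_q$ for large $q$, so $(R,\Delta,\ff^u)$ is sharply $F$-pure. Together with (c), this shows $\theta=\fpt$. For the inequality we use duality, as Pande does in the graded case \cite{Pan23}. The formula $(a,b)\mapsto\Phi_q(ab)^q \bmod\m$ defines a non-degenerate $k$-bilinear form on $R/L_q$. If $\fb$ is $\m$-primary and $n=\lceil\nu_\fb(q)/2\rceil$, the image of $\fb^n$ is isotropic, so it has at most half the total dimension. Hence $\ell(R/L_q)\leq2\,\ell(R/\fb^n)$. Divide by $q^d$ and let $q\to\infty$.
\end{proof}

\section{$F$-volume}
\label{sec:fvolume}

In this section we work in a fixed characteristic. We show that the $F$-volume is computed by ideals containing $\m^m$, up to an explicit error in which $p$ does not appear.

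\subsection{Stable ideals}
\label{sec:stable}

Let $x_1,\dots,x_d\in R$ be a separating transcendence basis of $K/k$. There is a unique $k$-algebra homomorphism
\[
K\longrightarrow K[[T_1,\dots,T_d]],\qquad f\longmapsto\sum_{\alpha\in\Z_{\geq0}^d}\partial_\alpha(f)\,T^\alpha,
\]
with $\partial_0=\mathrm{id}$ that sends $x_i$ to $x_i+T_i$. We call it the Taylor homomorphism.

\begin{definition}
A \emph{Taylor element} of $R$ is a non-zero $c\in\m^2$, together with a choice of $x_1,\dots,x_d$ as above, such that $c^{|\alpha|}\partial_\alpha(R)\subseteq R$ for all $\alpha$.
\end{definition}

Such elements are supplied by the classical Newton lemma, which is used in the same way in \cite[Section 2]{AA26} and \cite[Lemma 3.1]{LuP26}.

\begin{lemma}
\label{lem:newton}
Write $R$ as a localization of $k[x_1,\dots,x_d,y_1,\dots,y_r]/P$. Suppose that $G_1,\dots,G_r\in P$ and that $\delta=\det(\partial G_i/\partial y_j)$ is non-zero in $R$. Then every non-zero $c\in\delta^2\m^2$ is a Taylor element.
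\end{lemma}

\begin{proof}
Since $\delta\neq0$, we have $\Omega_{K/k(x)}=0$, so the $x_i$ form a separating transcendence basis. Let $G$ be the column vector of the $G_i$, let $M=(\partial G_i/\partial y_j)$, and let $U=(U_1,\dots,U_r)$ be new variables. Over $R$ we can expand
\[
G(x+\delta^2T,\;y+\delta U)=\delta\,MU+\delta^2H(T,U),
\]
where the entries of $H$ lie in the ideal $(T)+(U)^2$ of $R[T,U]$. By successive approximation, the equation $U=-\adj(M)H(T,U)$ has a solution with entries in $(T)R[[T]]$. For this solution, $Y=y+\delta U$ satisfies $G(x+\delta^2T,Y)=0$. As $\delta$ is invertible in $K$, this last equation has only one solution over $K[[T]]$ that is congruent to $y$ modulo $(T)$. Hence the homomorphism $f\mapsto\sum\delta^{2|\alpha|}\partial_\alpha(f)T^\alpha$ sends every $x_i$ and $y_j$ into $R[[T]]$. A series whose constant term is a unit is invertible, so it sends all of $R$ into $R[[T]]$.
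\end{proof}

Fix a Taylor element $c$. For $\tau\in k^d$ and $f\in R$, the series
\[
g_\tau(f)=\sum_\alpha\tau^\alpha c^{2|\alpha|}\partial_\alpha(f)
\]
converges in the completion $\widehat R$, because its $\alpha$-th term lies in $c^{|\alpha|}R$. The map $g_\tau$ is a local $k$-algebra homomorphism. It extends to an endomorphism of $\widehat R$ with $g_\tau(f)\equiv f \bmod c\widehat R$ for all $f$. Since $c\in\m^2$, this endomorphism induces the identity on the associated graded ring, so it is an automorphism.

\begin{definition}
An $\m$-primary ideal $J\subseteq R$ is \emph{stable} if $g_\tau(J\widehat R)=J\widehat R$ for all $\tau\in k^d$.
\end{definition}

Powers of stable ideals are stable. The following is a form of the invariance of splitting ideals proved in \cite[Section 2]{AA26}.

\begin{lemma}
\label{lem:Lstable}
In the setting of Section~\ref{sec:triple}, suppose that the Taylor element $c$ lies in $\fa$ and vanishes on the support of $\Delta$. Then every $L_q$ is stable.
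\end{lemma}

\begin{proof}
The automorphism $g_\tau$ maps each ideal of $\widehat R$ containing $c$ into itself, hence onto itself since $\widehat R$ is Noetherian. So it preserves $\fa\widehat R$ and each component of the pullback $\widehat\Delta$ of $\Delta$ to the normal domain $\widehat R$. Formation of $\Hom$ commutes with completion, and $L_q$ contains $\m^{[q]}$. Therefore, as in \cite[Corollary 3.7]{BST12}, $L_q\widehat R$ is the set of $r\in\widehat R$ such that $\varphi(F^e_*(r\,\fa^{n_q}\widehat R))\subseteq\m\widehat R$ for every $\varphi\in\Hom_{\widehat R}(F^e_*\widehat R((q-1)\widehat\Delta),\widehat R)$. This description is invariant under $g_\tau$.
\end{proof}

\subsection{Frobenius roots}

In a regular ring, an ideal preserved by all $R^q$-linear operators is a $q$-th Frobenius power; see \cite{ABL05}. Stable ideals have the same property up to a fixed factor. For the rest of the section, put
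\[
h=c^{2d},\qquad N=2d^2\mult(R/c).
\]

\begin{proposition}
\label{prop:root}
Let $J$ be a stable ideal and let $\fb=\{\,r\in R\mid r^q\in J\,\}$. Then
\[
h^qJ\subseteq\fb^{[q]}\subseteq J.
\]
\end{proposition}

\begin{proof}
The second inclusion is clear. Let $f\in J$. Modulo $J\widehat R$, the series $g_\tau(f)$ is a polynomial in $\tau$ with coefficients in $R/J$, because $J$ contains a power of $c$. This polynomial vanishes on $k^d$ and $k$ is infinite, so
\begin{equation}
\label{eq:coeff}
c^{2|\alpha|}\partial_\alpha(f)\in J\qquad\text{for all }\alpha.
\end{equation}

Now let $\alpha$ and $\beta$ range over $\{0,\dots,q-1\}^d$. The monomials $x^\beta$ form a basis of $K$ over $K^q$, so we can write $f=\sum_\beta f_\beta^q\,x^\beta$ with $f_\beta\in K$. The Taylor homomorphism fixes $q$-th powers modulo $(T_1^q,\dots,T_d^q)$. Hence
\[
\sum_\beta f_\beta^q\,(x+T)^\beta=\sum_\alpha\partial_\alpha(f)\,T^\alpha,
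\]
since both sides have degree less than $q$ in each $T_i$. Substitute $T=X-x$ and compare the coefficients of $X^\beta$. This gives
\[
f_\beta^q=\sum_{\alpha\geq\beta}\binom{\alpha}{\beta}(-x)^{\alpha-\beta}\,\partial_\alpha(f).
\]
Every $\alpha$ in this sum has $|\alpha|\leq dq$, so \eqref{eq:coeff} shows $(hf_\beta)^q\in J$. As $R$ is normal, $hf_\beta$ lies in $R$, and thus in $\fb$. Therefore $h^qf=\sum_\beta(hf_\beta)^qx^\beta\in\fb^{[q]}$.
\end{proof}

\begin{corollary}
\label{cor:root}
Let $L_\bullet$ be a $p$-family, and let $J$ be a stable ideal with $\m^{[q]}\subseteq J$ and $J^n\subseteq L_q$. For $m\in\Z_{>0}$, the ideal $\fb=\{\,r\in R\mid r^q\in J^m\,\}$ satisfies
\[
\m^m\subseteq\fb\subseteq\m,\qquad
\theta(\fb)\leq\frac{n+d-1}{m},\qquad
\frac{\mult(\fb)}{m^d}\leq\frac{\mult(J)}{q^d}+\frac Nm .
\]
\end{corollary}

\begin{proof}
The first assertion holds because $(\m^m)^{[q]}\subseteq J^m\subseteq\m$. Put $Q=\fb^{[q]}$. Proposition~\ref{prop:root}, applied to $J^m$, gives $h^qJ^m\subseteq Q\subseteq J^m$. By Lemma~\ref{lem:theta},
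\[
\theta(\fb)=q\,\theta(Q)\leq\frac qm\,\theta(J)\leq\frac{n+d-1}{m}.
\]

For each $j\geq1$ we have $Q^j\subseteq J^{mj}\subseteq(Q^j:h^{qj})$. The kernel and cokernel of multiplication by $h^{qj}=c^{2dqj}$ on $R/Q^j$ have the same length, so
\[
\ell(R/Q^j)-\ell(R/J^{mj})\leq\ell\bigl(R/(Q^j+c^{2dqj}R)\bigr)\leq2dqj\cdot\ell\bigl(R/(Q^j+cR)\bigr).
\]
The ideal $Q$ contains $(\m^m)^{[q]}$, which is a reduction of $\m^{mq}$. So the multiplicity of $Q$ on the $(d-1)$-dimensional ring $R/cR$ is at most $(mq)^{d-1}\mult(R/c)$. Multiplying the last display by $d!/j^d$ and letting $j\to\infty$, we obtain
\[
q^d\mult(\fb)-m^d\mult(J)\leq2d^2q\,(mq)^{d-1}\mult(R/c)=Nm^{d-1}q^d.\qedhere
\]
\end{proof}

\subsection{Approximation}

For a $p$-family $L_\bullet$ and $m\in\Z_{>0}$, set
\[
\Fvol_m(L_\bullet)=\inf\{\,\theta(\fb)^d\mult(\fb)\mid\m^m\subseteq\fb\subseteq\m\,\}.
\]
This is at least $\Fvol(L_\bullet)$. The central result of this section is a bound in the other direction.

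\begin{theorem}
\label{thm:approx}
Let $L_\bullet$ be a $p$-family of stable ideals. For all $m\in\Z_{>0}$ and $0<\eta\leq1$,
\[
\Fvol_m(L_\bullet)\leq(1+d\eta)^d\left(\Fvol(L_\bullet)+\binom{d+2}{2}\frac{N}{m\,\eta^d}\right).
\]
\end{theorem}

Corollary~\ref{cor:root} applies only to stable ideals, while $\Fvol$ is an infimum over all $\m$-primary ideals. We close this gap by solving a convex minimization problem, whose solution is unique and therefore invariant. This principle goes back to Kempf \cite{Kem78}. In the theory of normalized volumes, interpolation between two filtrations along a common adapted basis appears in \cite{XZ21,BLQ24}.

\begin{definition}
Let $\Lambda$ be a non-zero finite-dimensional commutative $k$-algebra. A \emph{weight} on $\Lambda$ is a function $\chi\colon\Lambda\to[0,1]\cup\{\infty\}$ which takes the value $\infty$ exactly at $0$ and satisfies
\[
\chi(\lambda a)=\chi(a),\qquad\chi(a+b)\geq\min\{\chi(a),\chi(b)\},\qquad\chi(ab)\geq\chi(a)+\chi(b)
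\]
for $a,b\in\Lambda$ and $\lambda\in k^\times$. The sets $\Lambda_\chi^u=\{\,a\mid\chi(a)\geq u\,\}$ are ideals. For fixed $0<\eta\leq1$, the \emph{energy} of $\chi$ is
\[
\cE(\chi)=\int_0^\eta2(\eta-u)\,\dim_k(\Lambda/\Lambda^u_\chi)\,du.
\]
\end{definition}

\begin{lemma}
\label{lem:kempf}
There is a weight $\chi$ on $\Lambda$ of minimal energy. For $0<u\leq\eta$, the ideal $\Lambda^u_\chi$ is the same for all such $\chi$. In particular, it is preserved by every $k$-algebra automorphism of $\Lambda$.
\end{lemma}

\begin{proof}
Call a basis $a_1,\dots,a_n$ of $\Lambda$ \emph{adapted} to $\chi$ if $\chi(\sum\lambda_ia_i)=\min\{\,\chi(a_i)\mid\lambda_i\neq0\,\}$ for all $\lambda_i\in k$. Any two flags in a vector space are split by a common basis, so any two weights have a common adapted basis. In an adapted basis,
\[
\cE(\chi)=\sum_{i=1}^n\psi(\chi(a_i)),\qquad\text{where }\psi(w)=\max\{\eta-w,0\}^2.
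\]

Fix a basis and write $a_ia_j=\sum_l\lambda_{ij}^la_l$. Through $w_i=\chi(a_i)$, the weights to which this basis is adapted correspond bijectively to the points of the non-empty compact convex polytope
\[
\{\,w\in[0,1]^n\mid w_l\geq w_i+w_j\text{ whenever }\lambda_{ij}^l\neq0\,\}.
\]
Only finitely many polytopes arise as the basis varies. Hence the continuous function $\sum\psi(w_i)$ attains its minimum on their union, which proves existence.

Let $\chi$ and $\chi'$ both have minimal energy. In a common adapted basis they give points $w,w'$ of one polytope, and the midpoint of $w$ and $w'$ is again a weight. The function $\psi$ is convex, and
\[
\psi\left(\frac{w_i+w_i'}{2}\right)<\frac{\psi(w_i)+\psi(w_i')}{2}
\]
unless $w_i=w_i'$ or $w_i,w_i'\geq\eta$. Minimality forces $\min\{w_i,\eta\}=\min\{w_i',\eta\}$ for all $i$. So $\Lambda^u_\chi=\Lambda^u_{\chi'}$ for $u\leq\eta$. The last assertion follows since composing a weight with an automorphism does not change its energy.
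\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
Fix an $\m$-primary ideal $\ff$, and put
\[
\omega=\int_0^\eta2(\eta-u)u^d\,du=\eta^{d+2}\Big/\binom{d+2}{2}.
\]
For each $q$, let $\chi_q$ be a weight of minimal energy on $\Lambda=R/L_q$. We estimate $\cE(\chi_q)$ from both sides.

Let $\nu=\nu_\ff(q)$. Since $\ff^\nu\Lambda=0$, the $\ff$-adic order on $\Lambda$ divided by $\nu$ is a weight. Its ideal at level $u$ is $\ff^{\lceil u\nu\rceil}\Lambda$, whose codimension is at most
\[
\ell(R/\ff^{\lceil u\nu\rceil})\leq\frac{\mult(\ff)}{d!}(u\nu)^d+O(q^{d-1}),
\]
uniformly for $0<u\leq1$. By minimality of $\chi_q$,
\begin{equation}
\label{eq:upper}
\limsup_{q\to\infty}\frac{d!\,\cE(\chi_q)}{q^d}\leq\omega\,\theta(\ff)^d\mult(\ff).
\end{equation}

For $0<u\leq\eta$, let $J_u\subseteq R$ be the preimage of $\Lambda^u_{\chi_q}$. It contains $L_q$, and so contains $\m^{[q]}$. Put $n=\lfloor1/u\rfloor+1$. A product of $n$ elements of $\Lambda^u_{\chi_q}$ has weight greater than $1$, hence is zero. Thus $J_u^n\subseteq L_q$, and in particular $J_u$ is proper. Because $L_q$ is stable, each $g_\tau$ induces an automorphism of $\Lambda$, so $J_u$ is stable by Lemma~\ref{lem:kempf}. We may therefore apply Corollary~\ref{cor:root} to $J_u$. Using $n+d-1\leq(1+d\eta)/u$ and then Lemma~\ref{lem:lech}, we find
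\[
\frac{u^d\Fvol_m(L_\bullet)}{(1+d\eta)^d}\leq\frac{\mult(J_u)}{q^d}+\frac Nm\leq\frac{d!\,\ell(R/J_u)}{q^d}+\frac{C_R}{q}+\frac Nm.
\]
Multiply by $2(\eta-u)$ and integrate over $0<u\leq\eta$ to get
\[
\frac{\omega\Fvol_m(L_\bullet)}{(1+d\eta)^d}\leq\frac{d!\,\cE(\chi_q)}{q^d}+\eta^2\left(\frac{C_R}{q}+\frac Nm\right).
\]
Let $q\to\infty$, apply \eqref{eq:upper}, and divide by $\omega$. Taking the infimum over $\ff$ completes the proof.
\end{proof}

\begin{remark}
The constant $C_R$ and the error term leading to \eqref{eq:upper} may depend on the characteristic. Both disappear when $q\to\infty$. Apart from $d$, the only datum of $R$ left in Theorem~\ref{thm:approx} is $\mult(R/c)$.
\end{remark}

\section{Applications}
\label{sec:applications}

\subsection{Reduction modulo $p$}

From now on, unless stated otherwise, $(R,\Delta,\fa^t)$ is a klt triple over $\C$, with $R=\mathcal O_{X,x}$ and $X$ affine. Fix a \emph{model} of it. This consists of a finitely generated $\Z$-algebra $B\subseteq\C$, a flat affine $B$-scheme $X_B$ of finite type, a section $x_B$ with ideal $\m_B$, a divisor $\Delta_B$ and an ideal $\fa_B$, which give back the original data over $\C$. For a closed point $\mu\in\Spec B$, let $(R_\mu,\Delta_\mu,\fa_\mu^t)$ be the induced data on the local ring of the geometric fiber at the marked point. Passing from the finite field $\kappa(\mu)$ to its algebraic closure does not affect the $F$-signature.

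A statement holds for \emph{general} $\mu$ if it holds at all closed points of a dense open subset of $\Spec B$. Limits over $\mu$ are taken along these open sets. For example, $\liminf_\mu a_\mu=\sup_U\inf_{\mu\in U}a_\mu$. When $B=\Z$ these are limits as $p\to\infty$. By Chevalley's theorem, we may enlarge $B$ when proving a statement for general $\mu$, so any finite amount of further data can be included in the model.

We use the following standard facts about reduction modulo $p$.
\begin{itemize}
\item[(R1)] For general $\mu$, the reduction $(R_\mu,\Delta_\mu,\fa_\mu^t)$ is a triple of dimension $d$ whose index is prime to the characteristic. Given an $\m$-primary ideal $\fb$ and $0\neq c\in\m$, we have $\mult(\fb_\mu)=\mult(\fb)$ and $\mult(R_\mu/c_\mu)=\mult(R/c)$ for general $\mu$, by generic freeness of the associated graded rings.
\item[(R2)] Given a non-zero proper ideal $\ff$, we have $\lct(\ff_\mu)\leq\lct(\ff)$ for general $\mu$. Indeed, one can reduce a divisor on a log resolution that computes $\lct(\ff)$.
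\item[(R3)] If $0\leq u<\lct(\ff)$, then $(R_\mu,\Delta_\mu,\fa_\mu^t\ff_\mu^u)$ is strongly $F$-regular, and in particular sharply $F$-pure, for general $\mu$.
\end{itemize}
For divisor pairs, (R3) is the theorem that klt pairs have strongly $F$-regular general reductions \cite[Corollary 3.4]{Tak04}; see also \cite{HY03}. The version with ideals follows from it. One increases $t$ and $u$ slightly to rational numbers, and replaces $\fa$ and $\ff$ by the averages of the divisors of sufficiently many general elements. The resulting pair is klt by Bertini's theorem.

So for general $\mu$, formula \eqref{eq:Lq} defines a $p$-family $L_{\mu,\bullet}$ on $R_\mu$. Here we take $\gamma$ to be the size of a fixed generating set of $\fa_B$. Let $\theta_\mu$ be the associated threshold. Combining (R2), (R3) and Lemma~\ref{lem:triple}, we see that for fixed $\ff$ and $0<\eps<1$,
\begin{equation}
\label{eq:fixed}
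(1-\eps)\lct(\ff)\leq\theta_\mu(\ff_\mu)\leq\lct(\ff_\mu)\leq\lct(\ff)\qquad\text{for general }\mu.
\end{equation}
Noetherian induction makes this uniform on bounded families. Parameter spaces of ideals of bounded colength play a similar role in \cite{BL21}.

\begin{lemma}
\label{lem:bounded}
Fix $m\in\Z_{>0}$ and $0<\eps<1$. For general $\mu$ the following holds. For every ideal $\fb$ of $R_\mu$ with $\m_\mu^m\subseteq\fb\subseteq\m_\mu$, there is an $\m$-primary ideal $\fb'\subseteq R$ such that
\[
\mult(\fb)=\mult(\fb')\qquad\text{and}\qquad(1-\eps)\lct(\fb')\leq\theta_\mu(\fb)\leq\lct(\fb)\leq\lct(\fb').
\]
\end{lemma}

\begin{proof}
Choose $z_1,\dots,z_n\in\m_B$ generating $\m_B/\m_B^m$ as a $B$-module. Let $H=\Spec B[w_{ij}]$, where $1\leq i,j\leq n$, and consider the ideal
\[
\mathcal B=\m_B^m+\Bigl(\sum\nolimits_jw_{ij}z_j\Bigm|1\leq i\leq n\Bigr)
\]
on $X_B\times_BH$. Every $\fb$ as in the statement is the fiber of $\mathcal B$ at a $\overline{\kappa(\mu)}$-valued point of $H$ over $\mu$, and the image of such a point is closed in $H$. Call a closed point of $H$ \emph{good} if the geometric fiber of $\mathcal B$ there admits an ideal $\fb'$ as required. We prove by Noetherian induction that for each closed $Z\subseteq H$ there is a dense open $U_Z\subseteq\Spec B$ over which all closed points of $Z$ are good.

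We may assume that $Z=\Spec B'$ is integral. If $Z$ does not dominate $\Spec B$, choose $U_Z$ disjoint from its image. Otherwise the inclusion $B\subseteq\C$ extends to an embedding $B'\subseteq\C$. Base change of $\mathcal B|_Z$ along this embedding gives an $\m$-primary ideal $\fb'\subseteq R$, and $\mathcal B|_Z$ is a model of $\fb'$ over $B'$. By (R1) and \eqref{eq:fixed} for this model, all closed points of some dense open $Z^\circ\subseteq Z$ are good. We can then take $U_Z=U_{Z\setminus Z^\circ}$.
\end{proof}

\begin{lemma}
\label{lem:uniformc}
There is a non-zero $c\in\m$ such that, for general $\mu$, the reduction $c_\mu$ is a Taylor element of $R_\mu$ for which all the ideals $L_{\mu,q}$ are stable, and $\mult(R_\mu/c_\mu)=\mult(R/c)$.
\end{lemma}

\begin{proof}
Choose a Noether normalization $\C[x_1,\dots,x_d]$ of the coordinate ring of $X$, and algebra generators $y_1,\dots,y_r$ over it. Let $G_j(x,y_j)$ be the minimal polynomial of $y_j$. Then $\delta=\prod_j\partial G_j/\partial y_j$ is non-zero in $R$. Take a non-zero $c\in\delta^2\m^2\fa$ vanishing on the support of $\Delta$. These properties pass to general reductions, so Lemmas~\ref{lem:newton} and~\ref{lem:Lstable} and (R1) apply.
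\end{proof}

\subsection{Normalized volume}

\begin{theorem}
\label{thm:limit}
For every klt triple over $\C$ and every model of it,
\[
\lim_\mu\Fvol(L_{\mu,\bullet})=\nvol(R,\Delta,\fa^t).
\]
In particular, $\lim_\mu\Fvol(R_\mu,\Delta_\mu)=\nvol(R,\Delta)$ for every klt pair.
\end{theorem}

\begin{proof}
Write $v=\nvol(R,\Delta,\fa^t)$. For a fixed $\m$-primary ideal $\fb\subseteq R$, (R1) and \eqref{eq:fixed} give $\Fvol(L_{\mu,\bullet})\leq\lct(\fb)^d\mult(\fb)$ for general $\mu$. Hence $\limsup_\mu\Fvol(L_{\mu,\bullet})\leq v$.

For the other direction, take $c$ from Lemma~\ref{lem:uniformc} and put $N=2d^2\mult(R/c)$. Fix $\eps,\eta\in(0,1)$ and $m\in\Z_{>0}$. By Lemma~\ref{lem:bounded}, we have $\Fvol_m(L_{\mu,\bullet})\geq(1-\eps)^dv$ for general $\mu$. Theorem~\ref{thm:approx} then gives
\[
\liminf_\mu\Fvol(L_{\mu,\bullet})\geq\left(\frac{1-\eps}{1+d\eta}\right)^dv-\binom{d+2}{2}\frac{N}{m\,\eta^d}.
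\]
Let $m\to\infty$, and then let $\eps,\eta\to0$. The statement for pairs follows from Lemma~\ref{lem:triple}(d).
\end{proof}

\begin{corollary}
\label{cor:signature}
For every $d$-dimensional klt triple over $\C$ and every model of it,
\[
\frac{\nvol(R,\Delta,\fa^t)}{d^d\,d!}\leq\liminf_\mu s(R_\mu,\Delta_\mu,\fa_\mu^t)\leq\limsup_\mu s(R_\mu,\Delta_\mu,\fa_\mu^t)\leq\frac{\nvol(R,\Delta,\fa^t)}{d!}.
\]
For a pair, the upper bound improves to $\nvol(R,\Delta)/(2^{d-1}d!)$.
\end{corollary}

\begin{proof}
Combine Theorem~\ref{thm:limit} with Proposition~\ref{prop:liu} and Lemma~\ref{lem:triple}(a),(d).
\end{proof}

\begin{remark}
We always have $s(R_\mu)\geq s(R_\mu,\Delta_\mu)$. So if $R$ is of klt type, but not necessarily $\Q$-Gorenstein, then $\liminf_\mu s(R_\mu)\geq\nvol(R,\Delta)/(d^d\,d!)$ for every klt boundary $\Delta$. Compared with \cite[Main Theorem 3]{LuP26}, this needs no grading, does not involve the embedding dimension, and is linear in the volume.
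\end{remark}

\subsection{Surfaces}

In dimension two we can identify the limit $F$-signature exactly.

\begin{theorem}
\label{thm:surfaces}
If $(R,\Delta)$ is a two-dimensional klt pair over $\C$, then
\[
\lim_\mu s(R_\mu,\Delta_\mu)=\frac{\nvol(R,\Delta)}{4}.
\]
\end{theorem}

The additional input is a sharper form of Proposition~\ref{prop:liu}, obtained by deforming $R/L_q$ to a reduced set of points.

\begin{lemma}
\label{lem:smoothing}
Let $S$ be the local ring at a closed point of a smooth surface over an algebraically closed field $k$ of characteristic $p$. Every $p$-family on $S$ satisfies $\Fvol(L_\bullet)\leq4\,s(L_\bullet)$.
\end{lemma}

\begin{proof}
Fix $q$ and put $a=\ell(S/L_q)$. Through the completion, we identify the ideals of finite colength in $S$ with the ideals of $k[x,y]$ cosupported at the origin. The Hilbert scheme of $a$ points in the affine plane is irreducible \cite{Fog68}. So there is an ideal $\mathcal I$ in $P=k[[\pi]][x,y]$ such that $P/\mathcal I$ is free of rank $a$ over $k[[\pi]]$, with special fiber $S/L_q$ and reduced generic fiber.

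Put $\mathcal C_n=\mathcal I^nP[1/\pi]\cap P$. The $k[[\pi]]$-module $P/\mathcal C_n$ is finite and torsion-free. Its rank, computed on the generic fiber, is $a\,n(n+1)/2$. The image $\fc_n$ of $\mathcal C_n$ in $k[x,y]$ therefore has colength $a\,n(n+1)/2$, and it lies between $L_q^n$ and $L_q$. Lech's inequality in the regular ring $S$ gives $\mult(\fc_n)\leq2\,\ell(S/\fc_n)=a\,n(n+1)$.

On the generic fiber $\mathcal I$ is locally generated by two elements, so $\mathcal I^{2q'}\subseteq\mathcal I^{[q']}P[1/\pi]$. Frobenius is flat on $P$, so $\pi$ is a non-zero-divisor on $P/\mathcal I^{[q']}$. Hence $\mathcal C_{2q'}\subseteq\mathcal I^{[q']}$. As $\mathcal C_n^j\subseteq\mathcal C_{nj}$, reduction modulo $\pi$ gives
\[
\fc_n^{\lceil2q'/n\rceil}\subseteq L_q^{[q']}\subseteq L_{qq'}
\]
for all $q'$. Thus $\theta(\fc_n)\leq2/(nq)$, and $\Fvol(L_\bullet)\leq4\,\frac{n+1}{n}\cdot\frac{a}{q^2}$. Let $n\to\infty$, and then take the lower limit over $q$.
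\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:surfaces}]
Suppose first that $R$ is regular. Lemmas~\ref{lem:smoothing} and~\ref{lem:triple}(a),(d) give $s(R_\mu,\Delta_\mu)=\Fvol(R_\mu,\Delta_\mu)/4$ for general $\mu$, and Theorem~\ref{thm:limit} applies.

In general $R$ is a quotient singularity \cite[Proposition 4.18]{KM98}. Both invariants depend only on the completion, so we may pass to an \'etale neighborhood. By Artin approximation, we may then assume that there is a finite local Galois extension $R\subseteq S$ which is \'etale in codimension one, with $S$ regular. Let $n$ be its degree and $\Delta_S$ the pullback of $\Delta$, so that $(S,\Delta_S)$ is klt. The finite degree formulas give $\nvol(S,\Delta_S)=n\,\nvol(R,\Delta)$ \cite[Theorem 1.3]{XZ21} and $s(S_\mu,\Delta_{S,\mu})=n\,s(R_\mu,\Delta_\mu)$ for general $\mu$ \cite[Theorem 4.4]{CRST18}. So the general case follows from the regular one.
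\end{proof}

\subsection{$F$-pure thresholds}

In \eqref{eq:fixed}, the open set of good reductions depends on the ideal. The next theorem gives a single open set for all ideals, including those that do not come from characteristic zero. Recall that $\theta_\mu=\fpt$ for pairs.

\begin{theorem}
\label{thm:thresholds}
Let $(R,\Delta,\fa^t)$ be a $d$-dimensional klt triple over $\C$, and let $0<\eps<1/d$. For general $\mu$, every non-zero proper ideal $\ff\subseteq R_\mu$ satisfies
\[
\left(\tfrac1d-\eps\right)\lct(\ff)\leq\theta_\mu(\ff)\leq\lct(\ff).
\]
\end{theorem}

\begin{proof}
The second inequality is Lemma~\ref{lem:triple}(b). For the first, take $c$ from Lemma~\ref{lem:uniformc}, and put $h=c^{2d}$ and $\lambda=\lct(hR)>0$. Choose $\eps'>0$ and $m\in\Z_{>0}$ such that
\[
\rho:=\frac{1-2\eps'}{d}-\frac{2}{m\lambda}\geq\frac1d-\eps.
\]
Let $\mu$ be general, so that Lemma~\ref{lem:uniformc} holds, Lemma~\ref{lem:bounded} holds for $m$ and $\eps'$, and $\theta_\mu(h_\mu R_\mu)\geq\lambda/2$. By Lemma~\ref{lem:triple}(b), every divisor $E$ over $R_\mu$ satisfies $\ord_E(h_\mu)\leq2A(E)/\lambda$.

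Given $\ff$ and $q$, put $\nu=\nu_\ff(q)$ and $\fb=\{\,r\in R_\mu\mid r^q\in L_{\mu,q}^m\,\}$. Corollary~\ref{cor:root} with $n=1$ shows that $\m_\mu^m\subseteq\fb\subseteq\m_\mu$ and $\theta_\mu(\fb)\leq d/m$. So $\lct(\fb)\leq d/((1-\eps')m)$ by Lemma~\ref{lem:bounded}, and there is a divisor $E$ over $R_\mu$ with
\[
\frac{1-2\eps'}{d}\,A(E)<\frac{\ord_E(\fb)}{m}.
\]
On the other hand, Proposition~\ref{prop:root} gives $h_\mu^q\,\ff^{\nu m}\subseteq h_\mu^qL_{\mu,q}^m\subseteq\fb^{[q]}$. Hence
\[
\frac{\ord_E(\fb)}{m}\leq\frac{\ord_E(h_\mu)}{m}+\frac\nu q\ord_E(\ff)\leq\frac{2A(E)}{m\lambda}+\frac\nu q\ord_E(\ff).
\]
Together these give $0\leq\rho\,A(E)<(\nu/q)\ord_E(\ff)$. Therefore $\rho\,\lct(\ff)\leq\nu/q$, and we conclude by letting $q\to\infty$.
\end{proof}

\subsection{Examples}
\label{sec:examples}

In both examples $R$ is the local ring of affine $d$-space at the origin, with $d\geq2$ and $\Delta=0$.

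\subsubsection{Powers of the maximal ideal}
Let $d-1\leq t<d$. By the formula for monomial ideals \cite[Theorem 4.20]{BST12}, in every characteristic $s(R_p,\m_p^t)$ is the volume of $\{\,u\in[0,1]^d\mid\sum u_i\geq t\,\}$, which is $(d-t)^d/d!$. Taking $\fb=\m$ in the definition shows $\nvol(R,\m^t)\leq(d-t)^d$. So the upper bound for triples in Corollary~\ref{cor:signature} is attained.

\subsubsection{Fermat hypersurfaces of degree $p+1$}
Let $t=0$ and $p\geq d$, and consider $f=x_1^{p+1}+\dots+x_d^{p+1}\in R_p$, one of the extremal forms studied in \cite{KKP22}. Blowing up the origin gives a log resolution, so $\lct(f)=d/(p+1)$. Since $f\in\m_p^{[p]}$, we have $\fpt(f)\leq1/p$. The ratio $\fpt(f)/\lct(f)$ is thus at most $(p+1)/(dp)$, and the constant $1/d$ in Theorem~\ref{thm:thresholds} cannot be increased. In particular, $F$-pure thresholds do not approach log canonical thresholds uniformly over all ideals, even though the $F$-volume converges to the normalized volume.

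\end{document}
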